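# UNBOUNDED ORBITS IN AUBRY-MATHER THEORY

Claude

*Autonomous unpublished manuscript*

**Résumé :** Soit $M$ une variété compacte dont le groupe fondamental possède un quotient acylindriquement hyperbolique, par exemple une variété à courbure strictement négative. Un lagrangien de Tonelli générique sur $M$, périodique en temps, admet des trajectoires dont la vitesse tend vers l'infini. Le système n'est supposé proche d'aucun système intégrable ou autonome.

**Abstract :** Let $M$ be a closed manifold whose fundamental group has an acylindrically hyperbolic quotient, for instance a negatively curved manifold. We prove that a generic time-periodic Tonelli Lagrangian on $M$ has trajectories whose speed tends to infinity. The system is not assumed to be close to an integrable or to an autonomous one.

&nbsp;

The variational theory of John Mather [16, 17] produces orbits which travel through phase space, provided certain sets of minimizing orbits are topologically small. Its goal is the instability predicted by Arnold [1]. A global form of this prediction is proposed in [17]: when $\dim H^1(M,\mathbb R)\geq 2$, a generic time-periodic Lagrangian should have trajectories going to infinity. The obstacle, stressed by Bernard in [2], is that little is known about the minimizing sets of a given system. The symplectic invariance proved in [2] allows one to study them by averaging when a small parameter is available.

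To our knowledge, the generic results obtained so far all rest on a small parameter or on a hyperbolic structure given in advance. They concern a priori unstable systems [3, 10], a priori chaotic maps [14], and nearly integrable systems [5, 9, 15]. The closest to ours are Mather's acceleration theorem and its extensions [7, 12, 13]. These give unbounded orbits for geodesic flows with a time-periodic potential, and for systems with a similar scaling at infinity. There, the small parameter is the inverse of the energy.

Here we assume only convexity, super-linearity and completeness. We prove that generic systems have trajectories going to infinity as soon as $\pi_1(M)$ has an acylindrically hyperbolic quotient. Moreover, these trajectories can move up and down through all supercritical levels in any prescribed order. This establishes Mather's prediction on all surfaces of negative Euler characteristic and on negatively curved manifolds of every dimension. It also applies to many manifolds with $H^1(M,\mathbb R)=0$. The case of the torus remains open, and our genericity is in the space of Lagrangians, not in the smaller space of potentials.

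We use minimizers on a covering space, following Morse [19] and Boyland and Golé [8]. We glue them by constrained minimization, as Mather [17] and Bessi [6] do. The difficulty is to make the gluing possible at all levels at once. Cheng and Yan [10] achieve this through the Hölder regularity of barrier functions along an invariant cylinder, and we have no cylinder. Bernard and Contreras [4] treat all cohomology classes at once, but their result concerns minimizing measures. Our tool is the isolation lemma of Mulmuley, Vazirani and Vazirani [20]. It shows that a random perturbation works on a polynomially short interval of levels, with a polynomially small probability of failure. The fundamental group then supplies as many independent attempts as we need.

## 1 Mather theory on a covering space

We fix the setting and state our main result, Theorem 1.5.

**1.1** Let $M$ be a closed connected Riemannian manifold of dimension $\nu$, and let $\mathbb T=\mathbb R/\mathbb Z$. We denote by $\mathcal L$ the set of $C^\infty$ functions $L(x,v,t)$ on $TM\times\mathbb T$ with the following properties.

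1. **Convexity.** $\partial_v^2L$ is positive definite.
2. **Super-linearity.** $L(x,v,t)/|v|\to\infty$ as $|v|\to\infty$, uniformly in $(x,t)$.
3. **Completeness.** The Euler-Lagrange flow is complete.

These are the Legendre transforms of the smooth Hamiltonians considered in [2]. A *trajectory* is a solution of the Euler-Lagrange equation.

For the Whitney $C^\infty$ topology, $\mathcal L$ is open in $C^\infty(TM\times\mathbb T)$, hence is a Baire space. Only completeness needs a comment. Exhaust the phase space by compact sets $Z_n$ such that orbits issued from $Z_n$ stay in the interior of $Z_{n+1}$ for $|t|\leq 1$. Orbits issued from the closure of $Z_{n+1}\setminus Z_n$ then stay in $\operatorname{int}Z_{n+2}\setminus Z_{n-1}$ for $|t|\leq1$. These conditions form a locally finite family of open conditions, and they forbid escape in finite time.

**1.2** Let $\tilde M\to M$ be a connected regular covering with group $G$ and base point $o$. We lift $L$ and the metric to $\tilde M$, and write $B(x,R)$ for closed balls. For a curve $\xi$ defined on an interval with integer end points, we set
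$$S_k(\xi)=\int \big(L(\xi,\dot\xi,t)+k\big)\,dt .$$
The critical value $c(L)$ is the least $k$ such that $S_k\geq0$ on all closed curves of $\tilde M$. It is finite, and $|c(L)-c(L')|\leq\sup|L-L'|$.

For a *level* $k>c(L)$, Mañé's potential is
$$\Phi_k(x,y)=\inf S_k(\xi),$$
where the infimum is over all integers $n\geq1$ and all absolutely continuous curves $\xi:[0,n]\to\tilde M$ from $x$ to $y$. It is $G$-invariant and satisfies the triangle inequality. A curve which realizes the potential between its end points is a *$k$-minimizer*. Its restrictions to intervals with integer end points are $k$-minimizers as well. The level plays the role of the energy, which is not conserved.

**1.3** A *$\lambda$-quasi-geodesic*, for $\lambda\geq 1$, is a $\lambda$-Lipschitz curve such that $|t-s|\leq\lambda\big(1+d(\xi(s),\xi(t))\big)$ for all $s,t$.

We assume that $G$ contains a free group $F$ on two generators $a,b$ with the three properties below. We view $F$ as the vertex set of its Cayley tree.

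1. **Non-distortion.** The map $u\mapsto uo$ is a quasi-isometric embedding of $F$ in $\tilde M$.
2. **Stability.** For each $\lambda$ there exists $R_1$ such that, for $u,v\in F$, every $\lambda$-quasi-geodesic from $uo$ to $vo$ stays within $R_1$ of $\{wo:w\in[u,v]\}$.
3. **Malnormality.** $F\cap gFg^{-1}=\{1\}$ for $g\in G\setminus F$.

**1.4** If $\pi_1(M)$ maps onto a free group of rank two, we can take $G=F$. More generally, a covering as in 1.3 exists whenever $\pi_1(M)$ has an acylindrically hyperbolic quotient. This follows from three known facts.

- Dividing by the maximal finite normal subgroup gives an acylindrically hyperbolic quotient $G$ without non-trivial finite normal subgroups [18].
- Such a group contains a hyperbolically embedded free subgroup $F$ of rank two, and $F\cap gFg^{-1}$ is finite, hence trivial, for $g\notin F$ [11].
- Quasi-geodesics of $G$ with end points in $F$ stay within a distance of $F$ which depends only on their constants [21].

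The last fact implies that $F$ is undistorted. It also implies stability, since such a quasi-geodesic is followed by a quasi-geodesic of the tree.

Non-elementary word hyperbolic groups are acylindrically hyperbolic, and so are non-trivial free products other than $\mathbb Z/2*\mathbb Z/2$. The hypothesis therefore holds for negatively curved manifolds of dimension at least two, for surfaces of negative Euler characteristic, and for their products with any closed manifold. By [18], it holds for every closed $3$-manifold whose fundamental group is not virtually polycyclic.

Some hypothesis on $M$ is necessary. If $M=\mathbb T$, KAM curves confine all orbits of every Lagrangian close to $v^2/2$.

**1.5 Theorem.** *Assume that $M$ has a covering as in 1.3, for instance that $\pi_1(M)$ has an acylindrically hyperbolic quotient. There exists a residual set $\mathcal R\subset\mathcal L$ with the following property. Let $L\in\mathcal R$, and let $(e_i)_{i\in\mathbb Z}$ be any sequence in $]c(L),\infty[$. Then there exist*

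- *levels $(k_j)_{j\in\mathbb Z}$, obtained by inserting finitely many intermediate values between each $e_i$ and $e_{i+1}$,*
- *integers $(t_j)_{j\in\mathbb Z}$ with $t_j-t_{j-1}\geq2$,*
- *a trajectory $\xi:\mathbb R\to\tilde M$,*

*such that $\xi$ is a $k_j$-minimizer on $[t_{j-1},t_j]$ for every $j$.*

**1.6 Corollary.** *For each $L\in\mathcal R$ there exists $V>0$ such that each of the behaviours*
$$|\dot\xi|\to\infty,\qquad\quad \limsup|\dot\xi|\leq V,\qquad\quad \liminf|\dot\xi|\leq V\ \text{ and }\ \limsup|\dot\xi|=\infty$$
*as $t\to-\infty$ can be combined, on one trajectory, with each of them as $t\to+\infty$.*

Indeed, the speed of $k$-minimizers is bounded at a fixed level by 2.1, and tends uniformly to infinity with $k$ by 2.2.

**1.7** In Section 2 we introduce a barrier function and the notion of a gate, and we show that gates yield the trajectories of Theorem 1.5. No genericity is used there. In Section 3 we show that a generic Lagrangian has gates at all levels, which completes the proof.

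## 2 A barrier with gates

We begin with three estimates of a classical kind. We give the proofs because uniformity in $L$ and $k$ will matter.

**2.1 Lemma.** *Let $L_0\in\mathcal L$, and let $I\subset\,]c(L_0),\infty[$ be a compact interval. There exist $\lambda\geq1$, $\delta>0$ and a compact set $Z\subset TM\times\mathbb T$ such that the following holds on the open set*
$$\mathcal V=\{L\in\mathcal L:\ \sup|L-L_0|<\delta,\ \|L-L_0\|_{C^2(Z)}<\delta\}.$$
*For $L,L'\in\mathcal V$ and $k,k'\in I$, we have $k>c(L)$, and:*

1. *Any two points are joined by a $k$-minimizer. The $k$-minimizers are trajectories and $\lambda$-quasi-geodesics.*
2. *$\Phi_k$ is $\lambda$-Lipschitz in each variable.*
3. *The positions of a $k$-minimizer at two distinct non-final integer times are at distance at least $1/\lambda$.*
4. *$|\Phi^L_k(x,y)-\Phi^{L'}_{k'}(x,y)|\leq\lambda\big(1+d(x,y)\big)\big(|k-k'|+\sup|L-L'|\big)$.*

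**Proof.** Take $\delta\leq 1$ with $2\delta\leq\min I-c(L_0)$, so that $k-c(L)\geq\delta$. Using a geodesic as a competitor gives $\Phi_k(x,y)\leq C(1+d(x,y))$. Closing a curve $\xi:[0,n]\to\tilde M$ from $x$ to $y$ by a geodesic gives
$$S_k(\xi)\geq\delta n-C\big(1+d(x,y)\big).$$
Hence only durations $n\leq 2C(1+d(x,y))/\delta$ compete in the definition of $\Phi_k$. For each duration, Tonelli's theorem in the form of [16] says that minimizers exist and are trajectories.

On a unit interval, the action of a $k$-minimizer is at most $C(1+\text{length})$. Super-linearity then bounds the length, hence the speed at one instant. Completeness of $L_0$ bounds the speed on the whole interval, and this bound persists on $\mathcal V$ if $Z$ is large and $\delta$ is small. This proves 1. The bound on durations gives 4. Deforming the first or last unit of time of a minimizer gives 2.

For 3, let $x,y$ be the positions at times $n<n'$, and let $z$ be the position at time $n'+1$. Then
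$$\Phi_k(x,y)=\Phi_k(x,z)-\Phi_k(y,z)\leq\lambda d(x,y).$$
On the other hand, $\Phi_k(x,y)\geq\Phi_k(x,x)-\lambda d(x,y)\geq\delta-\lambda d(x,y)$. Thus $d(x,y)\geq\delta/2\lambda$, and it remains to increase $\lambda$. ∎

**2.2 Lemma.** *Let $L\in\mathcal L$ and $V>0$. If $k$ is large enough, every $k$-minimizer of duration at least $2$ has speed larger than $V$ at all times.*

**Proof.** Suppose that the speed is at most $V$ at some instant. By completeness, it is bounded in terms of $V$ on an interval $[n,n+2]$ of the domain containing this instant. Compare this piece with the geodesic which joins its end points in time $1$. We get $2k+2\min L\leq k+C(V)$, which bounds $k$. ∎

**2.3 Lemma.** *For each $\lambda$ there exists an integer $R_0$, and for each $R$ there exists an integer $T=T(\lambda,R)$, with the following property. Let $w_0,\dots,w_q$ be the vertices of a segment of the tree, with $q>2T$. Let $\xi:[0,n]\to\tilde M$ be a $\lambda$-quasi-geodesic from $B(w_0o,R)$ to $B(w_qo,R)$. Then there exist integers*
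$$0<n_T\leq n_{T+1}\leq\dots\leq n_{q-T}<n$$
*such that $\xi(n_i)\in B(w_io,R_0)$ for all $i$, and $\xi([n_i,n_{i+1}])\subset B(w_io,R_0)$ for $i<q-T$.*

We say that $\xi$ *passes* $w_i$ at time $n_i$. Note that $R_0$ does not depend on $R$.

**Proof.** Let $\xi(s_0)$ be a point of $\xi$ closest to $w_0o$, and let $\xi(s_1)$ be one closest to $w_qo$. Both $s_0$ and $n-s_1$ are at most $\lambda(1+2R)$. For $T$ large, we have $s_0<s_1$ and $d(w_0o,w_qo)\geq3R$.

Extend $\xi|_{[s_0,s_1]}$ to $w_0o$ and $w_qo$ by minimizing geodesics of unit speed. For $z$ on the first geodesic, we have $d(z,\xi(s_0))\leq d(z,\xi(t))$ for all $t$, and similarly for the last one. The two geodesics have length at most $R$ and are at distance at least $R$ from each other. It follows that the extended curve is a $5\lambda$-quasi-geodesic. By stability, it stays within $R_1$ of the points $w_jo$, where $R_1$ depends only on $\lambda$.

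Let $n_i$ be the first integer of $[s_0,s_1]$ at which $\xi$ is within $R_1$ of some $w_jo$ with $j\geq i$. If $T$ is large and $T\leq i\leq q-T$, this time exists and is not the first integer of the interval. At time $n_i-1$, the curve is within $R_1$ of some $w_{j'}o$ with $j'<i$. By non-distortion, $j-j'$ is bounded in terms of $\lambda$, and so is $d(\xi(n_i),w_io)$. The quasi-geodesic property gives a similar bound on $[n_i,n_{i+1}]$. Finally, $n_i<n$ when $T$ is large. ∎

**2.4** Let $K$ and $R$ be positive integers. Consider

- a non-empty word $\gamma$ in the letters $a,b$, without inverses,
- a non-empty open set $U$ whose closure lies in $B(o,K)$,
- a real function $\Pi$ on a non-empty finite set of integers $p\geq R$.

For two levels $k,k'$, we define the barrier
$$E(x,y,x')=\min_{p,p'}\Big\{\Pi(p)+\Phi_k(\gamma^{-p}x,y)+\Phi_{k'}(y,b\gamma^{p'}x')+\Pi(p')\Big\}.$$
It is a finite-time analogue of the Peierls barrier, for curves which follow $\gamma$ many times, then $b$ once, then $\gamma$ again. We say that $(\gamma,U,\Pi)$ is a *$(K,R)$-gate from $k$ to $k'$* if
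$$\min_{y\in\partial U}E(x,y,x')>\min_{y\in\overline U}E(x,y,x')\qquad\text{for all }x,x'\in B(o,R).$$
If $k'=k$, we speak of a gate *at* $k$. By 2.1 and compactness, a gate remains a gate after small changes of $k$ and $k'$, and after a uniformly small change of $L$ within $\mathcal V$.

For a compact interval $I$, let $\mathcal O(I,K,R)$ be the set of $L\in\mathcal L$ which satisfy $c(L)<\min I$ and have a $(K,R)$-gate at every $k\in I$. This set is open.

**2.5 Proposition.** *Let $L\in\mathcal L$. Assume that, for each compact interval $I\subset\,]c(L),\infty[$ with rational end points, there exists $K$ such that $L\in\mathcal O(I,K,R)$ for all $R$. Then the conclusion of Theorem 1.5 holds for $L$.*

**Proof.** Write $]c(L),\infty[$ as a union of consecutive compact intervals $I_n$, $n\in\mathbb Z$, with rational end points. Let $K_n$ be the associated constants. Choose an integer $R^{(n)}$ larger than the numbers $R_0$ and $T(\lambda,K)$ of 2.3, where $\lambda$ is valid on $I_{n-1}\cup I_n\cup I_{n+1}$ and $K=\max(K_{n-1},K_n,K_{n+1})$.

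By compactness, there is a $(K_n,R^{(n)})$-gate between any two sufficiently close levels of $I_n$. We can therefore refine $(e_i)$ into a sequence $(k_j)$ such that $k_j$ and $k_{j+1}$ lie in a common interval $I_{n(j)}$, with a $(K_{n(j)},R^{(n(j))})$-gate $(\gamma_j,U_j,\Pi_j)$ from $k_j$ to $k_{j+1}$.

Fix an integer $J$. We minimize
$$\sum_{j=-J}^{J}\big(\Pi_j(p_j)+\Pi_j(p'_j)\big)+\sum_{j=-J+1}^{J}\Phi_{k_j}\big(y_{j-1},\ b\,\gamma_{j-1}^{p'_{j-1}}\gamma_j^{p_j}\,y_j\big)$$
over $y_j\in\overline U_j$ and $p_j,p_j'$ in the domain of $\Pi_j$. Consider an optimal choice, and choose a minimizer for each term of the second sum.

The words which appear are reduced. By 2.3 and the choice of the $R^{(n)}$, the $j$-th minimizer passes the vertex $b\gamma_{j-1}^{p'_{j-1}}$ at an interior integer time. Its duration is thus at least $2$, and its action equals
$$\Phi_{k_j}\big(y_{j-1},b\gamma_{j-1}^{p'_{j-1}}x_j\big)+\Phi_{k_j}\big(\gamma_j^{-p_j}x_j,y_j\big)$$
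for a point $x_j$ which lies in both $B(o,R^{(n(j-1))})$ and $B(o,R^{(n(j))})$.

Let $|j|<J$, and vary $(y_j,p_j,p'_j)$ alone. By the triangle inequality, $y_j$ must minimize on $\overline U_j$ the barrier $E(x_j,\cdot,x_{j+1})$ of the $j$-th gate. Hence $y_j\in U_j$.

After translations by elements of $G$ and by integer times, the minimizers form one continuous curve, with junction times $t_j$. We normalize it to be at $y_0$ at time $t_0=0$. For $|j|<J$, small deformations near $t_j$ are admissible because $U_j$ is open, and they do not change the durations. The curve therefore minimizes $\int L$ locally near $t_j$. By the first variation formula, $\partial_vL$ is continuous at $t_j$, and so is the velocity. The curve is a trajectory.

As $J\to\infty$, each duration $t_j-t_{j-1}$ stays bounded, and so do the position and the velocity at time $0$. A diagonal subsequence converges to the required trajectory. ∎

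## 3 The case of generic Lagrangian systems

We now construct gates. The main statement is Proposition 3.1, whose proof occupies 3.2 to 3.10.

**3.1 Proposition.** *Let $L_0,I,\mathcal V,\lambda$ be as in 2.1, let $R_0$ be given by 2.3, and set $K=R_0+1$. For every $R$, the set $\mathcal O(I,K,R)\cap\mathcal V$ is dense in $\mathcal V$.*

We first localize the problem. Fix $R$, a Lagrangian $L_1\in\mathcal V$ and an integer $r\geq2$. Let $\mathcal A$ be the space of functions $L_1+f$, with $f$ smooth and supported in $\{|v|\leq\lambda+1\}$, endowed with the $C^r$ distance. Small balls of $\mathcal A$ centered at $L_1$ are contained in $\mathcal V$. Every Whitney neighborhood of $L_1$ contains such a ball for some $r$.

It is enough to prove the following claim.

$(*)$ *Each $k_0\in I$ has a neighborhood $J$ in $I$, which is a compact interval, such that $\mathcal O(J,K,R)$ is dense in some ball $\mathcal B\subset\mathcal A$ centered at $L_1$.*

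Indeed, finitely many intervals $J$ cover $I$. The corresponding sets are open and dense in the smallest of the balls, so their intersection accumulates at $L_1$.

From now on, we fix $k_0$ and set
$$m=4\nu+2r+11.$$

**3.2** The following is a continuous version of the isolation lemma of [20].

**Lemma.** *Let $\mathcal C$ be a set, and let $S:\mathcal C\to\mathbb R$ be bounded from below. Let $\varphi_1,\dots,\varphi_D$ be bounded non-negative functions on $\mathcal C$, with $\max_\alpha\varphi_\alpha\geq h>0$ everywhere. For $\theta$ uniformly distributed in $[0,\varepsilon]^D$, set $S_\theta=S+\sum\theta_\alpha\varphi_\alpha$. Say that the index $\alpha$ is $\Delta$-selected if*
$$\inf_{\{\varphi_\alpha=0\}}S_\theta>\inf_{\mathcal C}S_\theta+\Delta .$$
*The probability that no index is $\Delta$-selected is at most $D\Delta/(h\varepsilon)$.*

If $\mathcal C$ is empty, we agree that all indices are selected. If $\alpha$ is selected, then $\varphi_\alpha>0$ on every element whose cost is within $\Delta$ of the infimum.

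**Proof.** Let $u_\alpha$ and $v_\alpha$ be the infima of $S_\theta$ on $\{\varphi_\alpha=0\}$ and on $\{\varphi_\alpha\geq h\}$. We have $\inf S_\theta=v_\alpha$ for some $\alpha$. If this index is not selected, then $v_\alpha\leq u_\alpha\leq v_\alpha+\Delta$.

Fix $\alpha$ and all the other coordinates of $\theta$. Then $u_\alpha$ does not depend on $\theta_\alpha$, while $v_\alpha$ increases with slope at least $h$. The two inequalities confine $\theta_\alpha$ to an interval of length at most $\Delta/h$. We conclude by summing over $\alpha$. ∎

**3.3** For $1\leq i\leq m$, set $\gamma_i=a^ib$. Let $P_i$ and $Q_i$ be the lines of the tree through $1$ which read
$$P_i:\ \cdots\gamma_i\gamma_i\,|\,\gamma_i\gamma_i\cdots,\qquad\qquad Q_i:\ \cdots\gamma_i\gamma_i\,|\,b\,\gamma_i\gamma_i\cdots,$$
where the bar marks the vertex $1$. The left half of $Q_i$ lies in $P_i$. From the vertex $b$ on, $Q_i$ lies in $bP_i$. Let $\mathcal F$ be the family of all $G$-translates of these $2m$ lines, viewed as subsets of $G$.

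**Property.**

1. *Two members of $\mathcal F$ whose images in $\tilde M$ are at finite Hausdorff distance are equal. The $2m$ lines lie in distinct $G$-orbits. The stabilizer of $P_i$ is $\langle\gamma_i\rangle$, and that of $Q_i$ is trivial.*
2. *A sequence in $\mathcal F$ whose members all meet a fixed finite set has a subsequence of one of two kinds. Either it is constant, or it consists of translates of one $Q_i$ and converges pointwise to a translate of $P_i$.*

**Proof.** Let $\Lambda,\Lambda'$ be among the $2m$ lines, with $g\Lambda o$ at finite Hausdorff distance from $\Lambda'o$. There are infinitely many $u\in\Lambda$, and corresponding $v\in\Lambda'$, for which $v^{-1}gu$ lies in a fixed finite set. Two such pairs give the same value, so $gu_1u_2^{-1}g^{-1}=v_1v_2^{-1}$ with $u_1\neq u_2$. By malnormality, $g\in F$.

Two lines of a tree at finite Hausdorff distance coincide. Hence $g\Lambda=\Lambda'$, and the two bi-infinite words agree up to a shift. Now $i$ is the length of the runs of $a$, the word $\gamma_i$ is not a proper power, and $bb$ occurs once in $Q_i$ and never in $P_i$. This proves 1.

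For 2, we may assume that all the lines contain the same element of $G$ and are translates of the same line. Read from this element, they give shifts of one word. Along a subsequence, the shifted word is constant, or else the factor $bb$ goes to infinity. ∎

**3.4** The next lemma allows us to act separately on the minimizers which follow different lines.

A *function of type $P_i$* is a smooth $\gamma_i$-invariant function on $\tilde M\times\mathbb T$. A *function of type $Q_i$* is a smooth function supported in $B(o,K)\times\mathbb T$. We shall associate to each function $\psi$ of one of these $2m$ types a function $\psi^\sharp$ on $TM\times\mathbb T$. The construction depends on the type, and we identify $\psi^\sharp$ with its lift. We then define two subsets of $T\tilde M\times\mathbb T$.

- $\mathcal T(P_i)$ is the set of $(x,v,t)$ at which $\psi^\sharp=\psi(x,t)$ for all $\psi$ of type $P_i$, and $\psi^\sharp=0$ for all the other types.
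- $\mathcal T(Q_i)$ is the set of $(x,v,t)$ at which $\psi^\sharp=\psi(x,t)$ for all $\psi$ of type $Q_i$, and $\psi^\sharp=0$ for the types $P_j,Q_j$ with $j\neq i$.

**Lemma.** *There exist linear maps $\psi\mapsto\psi^\sharp$, bounded for the $C^r$ norms and with values supported in $\{|v|\leq\lambda+1\}$, a time $T_0$, an open ball $\mathcal B\subset\mathcal A$ centered at $L_1$, and a compact interval $J$ which is a neighborhood of $k_0$ in $I$, with the following property.*

*Let $\Lambda$ be one of the lines $P_i,Q_i$. Let $\xi$ be a $k$-minimizer of a Lagrangian of $\mathcal B$, with $k\in J$. If $\xi$ is defined and stays within $R_0$ of $\Lambda o$ on $[t-T_0,t+T_0]$, then $(\xi(t),\dot\xi(t),t)\in\mathcal T(\Lambda)$.*

**Proof.** For $\Lambda\in\mathcal F$, let $\mathcal N(\Lambda)\subset T\tilde M\times\mathbb T$ be the union of the orbits of $L_1$ which stay within $R_0$ of $\Lambda o$ and are $k_0$-minimizers on all intervals with integer end points. Such an orbit is a bi-infinite quasi-geodesic, so it is at finite Hausdorff distance from $\Lambda o$. By 3.3, the sets $\mathcal N(\Lambda)$ are pairwise disjoint.

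Limits of minimizers are minimizers, by 2.1. Together with 3.3, this shows that the following sets are closed:

- each $\mathcal N(\Lambda)$;
- the union $X_i$ of the $\mathcal N(\Lambda)$, over all $\Lambda$ other than $P_i$ and the translates of $Q_i$;
- the union $Y_i$ of the $\mathcal N(\Lambda)$, over all $\Lambda\neq Q_i$.

Choose a smooth $\gamma_i$-invariant function $\chi_i$, equal to $1$ near $\mathcal N(P_i)$, whose support is compact modulo $\gamma_i$ and avoids $X_i$. Choose a smooth compactly supported function $\chi'_i$, equal to $1$ near the part of $\mathcal N(Q_i)$ above $B(o,K)$, whose support avoids $Y_i$. We take both supports in $\{|v|\leq\lambda+1\}$. For $\psi$ of type $P_i$ and of type $Q_i$ respectively, we set
$$\psi^\sharp=\sum_{g\in G/\langle\gamma_i\rangle}(\chi_i\psi)\circ g^{-1},\qquad\qquad\psi^\sharp=\sum_{g\in G}(\chi'_i\psi)\circ g^{-1}.$$
These sums are locally finite and $G$-invariant.

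Suppose that no choice of $T_0,\mathcal B,J$ works. Then there are a line $\Lambda$ of index $i$ and points $z_n\notin\mathcal T(\Lambda)$ lying on minimizers which follow $\Lambda$ for longer and longer times on both sides. Their Lagrangians tend to $L_1$ and their levels tend to $k_0$. Whenever a sequence of translates $g_nz_n$ is bounded, a subsequence converges to a point of $\mathcal N(\Lambda_\infty)$, where $\Lambda_\infty$ is a limit of the lines $g_n\Lambda$. We use this observation three times, each time for large $n$.

First, suppose that $g_nz_n\in\operatorname{supp}\chi'_j$. Then $\Lambda_\infty=Q_j$. By 3.3, this forces $\Lambda=Q_j$ and $g_n=1$.

Next, suppose that $g_nz_n\in\operatorname{supp}\chi_j$. After multiplying $g_n$ by a power of $\gamma_j$, the sequence is bounded. Then $\Lambda_\infty$ is $P_j$ or a translate of $Q_j$, so $j=i$. If moreover $\Lambda=P_i$, then $g_nP_i=P_i$, so $g_n\in\langle\gamma_i\rangle$.

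Finally, the observation gives $\chi_i(z_n)=1$ if $\Lambda=P_i$. It gives $\chi'_i(z_n)=1$ if $\Lambda=Q_i$ and $z_n$ lies above $B(o,K)$.

These three facts imply that $z_n\in\mathcal T(\Lambda)$, a contradiction. ∎

**3.5** We shall prove $(*)$ with these $J$ and $\mathcal B$. Fix $L\in\mathcal B$. Let $\eta$ be the inverse of a large integer, and set
$$N=\eta^{-(2\nu+r+3)},\qquad W=N\eta^{-2}.$$
From now on, $C$ denotes constants which do not depend on $\eta$, on the level, or on the random parameters introduced below.

Let $\beta:[0,\infty[\,\to[0,1]$ be smooth, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty[$. For $z\in\tilde M$ and small $s>0$, set
$$\psi_{z,s}(x,t)=\beta\big(d(x,z)/s\big)\,\beta\big(d(t,\mathbb Z)/s\big).$$
A curve $\zeta$ of speed at most $\lambda$, defined on an interval with integer end points, has two properties.

- Each non-final integer time $n$ with $d(\zeta(n),z)\leq s$ contributes at least $s/\lambda$ to $\int\psi_{z,s}(\zeta(t),t)\,dt$.
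- If this integral is positive, then $d(\zeta(n),z)\leq6\lambda s$ at some integer time $n$.

For each $i$, choose a maximal $\eta$-separated set, modulo $\gamma_i$, in the closed $R_0$-neighborhood of $P_io$. It has $D_i\leq C\eta^{-\nu}$ points $x_{i\alpha}$, which we represent at bounded distance from $o$. The functions
$$\psi_{i\alpha}=\sum_{p\in\mathbb Z}\psi_{\gamma_i^px_{i\alpha},\,\eta}$$
are of type $P_i$, and their supports have bounded overlap.

Fix also a small $s_0>0$, independent of $\eta$, with $6\lambda s_0<1/(4\lambda)$. Choose a finite $s_0$-dense set of points $y_\alpha$ in $B(o,R_0)$. We write $\psi'_{i\alpha}$ for the function $\psi_{y_\alpha,s_0}$, considered as a function of type $Q_i$.

Choose independent random variables $\theta_{i\alpha}$, uniform in $[0,\eta^{r+1}]$, and $\theta'_{i\alpha}$, uniform in $[0,\eta^{1/2}]$. Set
$$f_i=\sum_\alpha\theta_{i\alpha}\psi_{i\alpha}^\sharp,\qquad f'_i=\sum_\alpha\theta'_{i\alpha}(\psi'_{i\alpha})^\sharp,\qquad f=\sum_{i=1}^m(f_i+f'_i).$$
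We have $\|f\|_{C^r}\leq C\eta^{1/2}$, and the same bound holds for each $f_i$. For small $\eta$, the Lagrangians $L+f$ and $L+f_i$ therefore belong to $\mathcal B$. We shall prove that $L+f\in\mathcal O(J,K,R)$ with positive probability.

In 3.6 to 3.9, we fix an index $i$ and a level $k\in J$, and we write $\gamma=\gamma_i$. Unless another Lagrangian is indicated, actions, potentials and minimizers are those of $L+f$.

**3.6 Lemma.** *There is a number $\ell$, which depends continuously on $\theta_i=(\theta_{i\alpha})_\alpha$ and on no other random parameter, such that*
$$\big|\Phi_{k'}(\gamma^{-p}x,b\gamma^{p'}x')-(p+p')\ell\big|\leq C$$
*whenever $x,x'\in B(o,R)$, $\;W/4\leq p,p'\leq2W$, and $k'\in J$ satisfies $|k'-k|\leq1/W$.*

**Proof.** Set $u(p)=\Phi_k^{L+f_i}(o,\gamma^po)$. By 2.3 and the Lipschitz property, $|u(p+q)-u(p)-u(q)|\leq C$. Hence $\ell=\lim u(p)/p$ exists, and $|u(p)-p\ell|\leq C$. It is continuous in $\theta_i$ by 2.1.

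Consider a $k$-minimizer from $o$ to $\gamma^po$, for either of the Lagrangians $L+f$ and $L+f_i$. By 2.3 and 3.4, it lies in $\mathcal T(P_i)$ except during a bounded time. The two Lagrangians agree on $\mathcal T(P_i)$, so $|\Phi_k(o,\gamma^po)-u(p)|\leq C$. For $p\leq2W$, replacing $k$ by $k'$ adds a bounded error, by 2.1.

Finally, a $k'$-minimizer from $\gamma^{-p}x$ to $b\gamma^{p'}x'$ passes the vertex $1$. Its action is therefore $\Phi_{k'}(o,\gamma^po)+\Phi_{k'}(o,\gamma^{p'}o)$, up to a bounded error. ∎

**3.7** Our first selection produces a point near which all long minimizers along $P_i$ must pass.

Fix a constant $C_1$ such that, for large $N$, the $\lambda$-quasi-geodesics from $B(o,R_0)$ to $B(\gamma^No,R_0)$ have duration in $[N/C_1,C_1N]$. Let $\mathcal C$ be the set of $C^1$ curves $\zeta:[0,n]\to\tilde M$, with $n$ an integer in this interval, such that:

- $\zeta$ goes from $B(o,R_0)$ to $B(\gamma^No,R_0)$;
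- $\zeta$ has speed at most $\lambda$ and stays within $R_0$ of $P_io$;
- $(\zeta,\dot\zeta,t)$ stays in $\mathcal T(P_i)$.

This set does not depend on the random parameters. On $\mathcal C$, we have
$$S_k(\zeta)=S^L_k(\zeta)+\sum_\alpha\theta_{i\alpha}\varphi_\alpha(\zeta),\qquad\varphi_\alpha(\zeta)=\int\psi_{i\alpha}(\zeta(t),t)\,dt .$$
By 3.5, $\max_\alpha\varphi_\alpha\geq N\eta/(C_1\lambda D_i)$.

We apply 3.2 with $\Delta=4\lambda R_0+2$. The probability that no index is selected is at most
$$\frac{C\,D_i^2}{N\eta\cdot\eta^{r+1}}\leq C\eta .$$
If some index is selected, let $x_*$ be the point $x_{i\alpha}$ of the first one. This is a measurable function of $\theta_i$ alone.

**Property.** *Assume that $x_*$ is defined, and let $k'\in J$ satisfy $|k'-k|\leq1/W$. Every $k'$-minimizer which belongs to $\mathcal C$ is, at some integer time, within $6\lambda\eta$ of a point $\gamma^qx_*$, $q\in\mathbb Z$.*

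**Proof.** Let $\xi$ be such a minimizer, and let $\zeta\in\mathcal C$. Since $\Phi_{k'}$ is $\lambda$-Lipschitz in each variable, $S_{k'}(\xi)\leq S_{k'}(\zeta)+4\lambda R_0$. On $\mathcal C$, we have $|S_k-S_{k'}|\leq C_1N/W\leq1$. Hence $S_k(\xi)$ is within $\Delta$ of the infimum. The selected function $\varphi_\alpha$ is thus positive on $\xi$, and 3.5 applies. ∎

**3.8** Our second selection concerns the curves which go from $x_*$ to $x_*$ along $Q_i$.

Fix a value of $\theta_i$ for which $x_*$ is defined. Let $\mathcal C'$ be the set of triples $(q,q',\zeta)$, where $q,q'$ are integers in $[N/2,3N]$ and $\zeta:[0,n]\to\tilde M$ is a $C^1$ curve of integer duration $n\leq C_2N$, such that:

- $\zeta$ goes from $B(\gamma^{-q}x_*,6\lambda\eta)$ to $B(b\gamma^{q'}x_*,6\lambda\eta)$;
- $\zeta$ has speed at most $\lambda$, and visits $B(o,R_0)$ at a non-final integer time;
- $(\zeta,\dot\zeta,t)$ stays in $\mathcal T(Q_i)$.

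Here $C_2$ is so large that all $\lambda$-quasi-geodesics with such end points have duration at most $C_2N$. The cost of a triple is
$$S_k(\zeta)-(q+q')\ell=S_k^{L+f_i}(\zeta)-(q+q')\ell+\sum_\alpha\theta'_{i\alpha}\int\psi'_{i\alpha}(\zeta(t),t)\,dt .$$
At least one of the integrals is $s_0/\lambda$ or more, and their number does not depend on $\eta$.

We apply 3.2 to the variables $\theta'_{i\alpha}$, with $\Delta'=(24\lambda^2+7)\eta$. The conditional probability that no index is selected is at most $C\eta^{1/2}$. If some index is selected, let $y_*$ be the corresponding point $y_\alpha$.

We say that *$i$ succeeds at $k$* if both $x_*$ and $y_*$ are defined. This event is measurable, because for each possible $x_*$ the finite infima which define it are continuous in the parameters. It depends only on the variables $\theta_{i\alpha}$ and $\theta'_{i\alpha}$ of index $i$. Its probability is at least $1-C\eta^{1/2}$.

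**3.9 Lemma.** *If $\eta$ is small and $i$ succeeds at $k$, then $L+f$ has a $(K,R)$-gate at every $k'\in J$ such that $|k'-k|\leq1/W$.*

**Proof.** Let $U$ be the open ball of center $y_*$ and radius $1/(2\lambda)$. On the integers of $[W/4,2W]$, set
$$\Pi(p)=-p\ell+\frac\eta N\,|p-W| .$$
We show that $(\gamma,U,\Pi)$ is a gate at $k'$. Fix $x,x'\in B(o,R)$, and set
$$E_0=\min_{p,p'}\Big\{\Pi(p)+\Phi_{k'}(\gamma^{-p}x,b\gamma^{p'}x')+\Pi(p')\Big\}.$$
Call *optimal curve* a $k'$-minimizer from $\gamma^{-p}x$ to $b\gamma^{p'}x'$, for a pair $(p,p')$ which realizes $E_0$. We claim that every optimal curve $\xi$ is, at an interior integer time, within $1/(4\lambda)$ of $y_*$.

Compare $(p,p')$ with $(W,W)$. By 3.6,
$$|p-W|+|p'-W|\leq CN/\eta=C\eta W.$$
Hence $p$ and $p'$ belong to $[W/2,3W/2]$. By 2.3, the curve $\xi$ passes in order all the vertices of $Q_i$ between $\gamma^{-4N}$ and $b\gamma^{4N}$, and stays within $R_0$ of them meanwhile. When $N$ is large, it needs a time larger than $T_0$ to follow $\gamma^N$. So 3.4 applies to the three pieces which we now consider.

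Take the piece of $\xi$ between its passages at $\gamma^{-2N}$ and at $\gamma^{-N}$. Its translate by $\gamma^{2N}$ belongs to $\mathcal C$. By 3.7, it contains an integer time $t_1$ such that $\xi(t_1)\in B(\gamma^{-q}x_*,6\lambda\eta)$ for some $q$. In the same way, the piece between $b\gamma^N$ and $b\gamma^{2N}$ contains an integer time $t_2$ such that $\xi(t_2)\in B(b\gamma^{q'}x_*,6\lambda\eta)$ for some $q'$. By non-distortion, $q$ and $q'$ belong to $[N-C,2N+C]$. The middle piece $\xi_0=\xi|_{[t_1,t_2]}$ lies in $\mathcal T(Q_i)$ and passes the vertex $1$. Hence $(q,q',\xi_0)\in\mathcal C'$, after a shift of time.

Let $(\tilde q,\tilde q',\zeta)$ be any element of $\mathcal C'$. We use it to replace $\xi_0$. Set
$$\tilde p=p+\tilde q-q,\qquad\tilde p'=p'+\tilde q'-q'.$$
These integers differ from $p$ and $p'$ by at most $3N$, so they lie in the domain of $\Pi$.

Translate the part of $\xi$ before $t_1$ by $\gamma^{q-\tilde q}$. It now starts at $\gamma^{-\tilde p}x$ and ends within $12\lambda\eta$ of the initial point of $\zeta$. Translate the part after $t_2$ by $b\gamma^{\tilde q'-q'}b^{-1}$. It now starts within $12\lambda\eta$ of the final point of $\zeta$ and ends at $b\gamma^{\tilde p'}x'$. The triangle inequality and the Lipschitz property give
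$$\Phi_{k'}(\gamma^{-\tilde p}x,b\gamma^{\tilde p'}x')\leq S_{k'}(\xi)-S_{k'}(\xi_0)+S_{k'}(\zeta)+24\lambda^2\eta .$$
We also have $\Pi(\tilde p)-\Pi(p)\leq-(\tilde q-q)\ell+3\eta$, and similarly for $p'$. Since $(p,p')$ is optimal,
$$S_{k'}(\xi_0)-(q+q')\ell\leq S_{k'}(\zeta)-(\tilde q+\tilde q')\ell+(24\lambda^2+6)\eta .$$
Replacing $k'$ by $k$ on both sides adds an error of at most $2C_2N/W\leq\eta$. The cost of $(q,q',\xi_0)$ is thus within $\Delta'$ of the infimum on $\mathcal C'$. By 3.8 and 3.5, $\xi_0$ is at some integer time within $6\lambda s_0<1/(4\lambda)$ of $y_*$. This proves the claim.

Now $E(x,y,x')\geq E_0$ for all $y$, with equality exactly when $y$ is the position of an optimal curve at an interior integer time. By the claim, the minimum of $E(x,\cdot,x')$ on $\overline U$ is $E_0$.

Suppose that this value were reached at some $y\in\partial U$. An optimal curve would then pass through $y$, and through a point within $1/(4\lambda)$ of $y_*$, at two distinct interior integer times. These two points are at distance at most $3/(4\lambda)$, which contradicts item 3 of 2.1. Since $\partial U$ is compact, the gate inequality follows. ∎

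**3.10 Proof of Proposition 3.1.** Choose a $1/W$-dense subset of $J$ with at most $CW$ elements. At each of its levels $k$, the $m$ events "$i$ succeeds at $k$" are independent. The probability that all indices fail at one of these levels is therefore at most
$$CW\,(C\eta^{1/2})^m\leq C'\,\eta^{m/2-(2\nu+r+5)}=C'\eta^{1/2}.$$
For small $\eta$, we can thus choose the parameters so that some index succeeds at each of these levels. By 3.9, $L+f\in\mathcal O(J,K,R)$. Since $\|f\|_{C^r}\leq C\eta^{1/2}$ is arbitrarily small, this proves $(*)$, and the proposition. ∎

**3.11 Proof of Theorem 1.5.** For a compact interval $I$ with rational end points and an integer $K$, let $\mathcal W(I,K)$ be the interior of
$$\bigcap_R\overline{\mathcal O(I,K,R)}.$$
Since $\mathcal O(I,K,R)$ is open, the set $\mathcal W(I,K)\setminus\mathcal O(I,K,R)$ is nowhere dense. Let $\mathcal R$ be the complement of the union of these countably many sets. It is residual.

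Let $L\in\mathcal R$, and let $I\subset\,]c(L),\infty[$ be a compact interval with rational end points. By 3.1, $L\in\mathcal W(I,K)$ for some $K$. Hence $L\in\mathcal O(I,K,R)$ for all $R$, and Proposition 2.5 applies. ∎
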